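# Shattering is the barrier for stable algorithms in random k-SAT, but not in hypergraph 2-colouring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Achlioptas and Coja-Oghlan showed that the solution spaces of random $k$-SAT and random hypergraph 2-colouring shatter at a density $\alpha_{\rm sh}$. They proposed that this transition is what stops algorithms. We prove two results for large $k$.

For $k$-SAT and NAE-$k$-SAT, all stable algorithms, including polynomials of degree $o(n)$, fail above $(1+\varepsilon)\alpha_{\rm sh}$. For $k$-SAT this matches the best known algorithm and proves a conjecture of Bresler and Huang. The previous bound was $4.911\,\alpha_{\rm sh}$.

For hypergraph 2-colouring the proposal is false. We give a polynomial-time algorithm that succeeds at density $1.2\,\alpha_{\rm sh}$.

## 1. Introduction

A random formula $\Phi$ has $n$ variables and $m$ independent clauses. Each clause is a uniform $k$-tuple of the $2n$ literals. An assignment $x\in\{\pm1\}^n$ violates a clause

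- in *$k$-SAT*, if all its literals are false;
- in *NAE-$k$-SAT*, if they are all false or all true.

A random hypergraph has $m$ independent uniform $k$-subsets of $[n]$ as edges. A 2-colouring is *proper* if no edge is monochromatic.

Let $q=2^{-k}$ for $k$-SAT and $q=2^{1-k}$ for the other two problems. Put
$$\alpha_{\rm sh}=\frac{\ln k}{kq}.$$
The *density* is $m/n$. We write $d(x,y)$ for Hamming distance divided by $n$. "W.h.p." means with probability tending to 1 as $n\to\infty$ with $k$ fixed.

### Previous results

Achlioptas and Coja-Oghlan [1] proved that $k$-SAT and hypergraph 2-colouring shatter above density $(1+o_k(1))\alpha_{\rm sh}$. The geometry around typical $k$-SAT solutions is now known in much finer detail [18]. Algorithms need not find typical solutions, however, so these results do not locate the algorithmic threshold.

**Satisfiability.** Coja-Oghlan's algorithm Fix [8] solves $k$-SAT up to $(1-o_k(1))\alpha_{\rm sh}$. Local algorithms and low-degree polynomials can simulate it up to a small error [5].

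Gamarnik and Sudan [11] ruled out balanced sequential local algorithms for NAE-$k$-SAT above about $\alpha_{\rm sh}\ln k$. Bresler and Huang [5] ruled out local algorithms and low-degree polynomials for $k$-SAT above $\kappa^*\alpha_{\rm sh}$, where $\kappa^*\approx4.911$. They noted that their method stalls at a constant of at least about $1.716$, and conjectured that the correct constant is 1. Huang and Sellke [13] strengthened the conclusion to vanishing success probability at degree $o(n)$, with the same $\kappa^*$. Failure at $\alpha_{\rm sh}$ itself was known only for particular algorithms, such as survey propagation guided decimation [12].

**Hypergraph 2-colouring.** The best proven algorithm reaches density $O(2^k/k)$ [2]. Even reaching $\alpha_{\rm sh}$ was open; see [17]. In physics calculations, reweighting the solutions has moved the clustering threshold only in its third-order term [6].

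**Graph colouring.** This is the third problem in [1]. Here the barrier for local and low-degree algorithms already follows from the results on independent sets in [16, 19, 13].

### New results

In the next three statements the problem is $k$-SAT or NAE-$k$-SAT, and
$$0<\varepsilon\le1,\qquad \gamma=\varepsilon^3/2000,\qquad k\ge k_0(\varepsilon),\qquad n\ge n_0(k,\varepsilon),\qquad m\ge(1+\varepsilon)\alpha_{\rm sh}n .$$
A *near-solution* is an assignment violating at most $\gamma qm$ clauses. The formula $\Phi_\rho$ is obtained from $\Phi$ by resampling each clause independently with probability $\rho$. When we compare two runs of a randomized algorithm, both use the same internal randomness.

**Theorem 1.** *Let $A$ be any randomized map that returns either a near-solution of its input or "fail". Let $p$ be its success probability on $\Phi$. For every $\rho\in[1/n,\gamma/2]$,*
$$p^2\le e^{-\rho n/k^2}+\Pr\big[A\text{ succeeds on }\Phi\text{ and }\Phi_\rho,\ \text{and } d(A(\Phi),A(\Phi_\rho))>\gamma/k\big].$$

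Following [5], say that a randomized map $f$ from formulas to $\mathbb R^n$ *succeeds* if some near-solution $x$ has $x_if_i(\Phi)\ge1$ for all but at most $\gamma n/(3k)$ indices $i$. In particular, outputting a solution counts as success.

**Corollary 2.** *Fix $\alpha\ge(1+\varepsilon)\alpha_{\rm sh}$, let $m=\lceil\alpha n\rceil$, and let $p$ be the success probability of $f$.*

*(a) Low degree. Suppose each $f_i$ is a sum of functions of at most $D$ clauses, and $\mathbb E\|f\|^2\le\Gamma n$, where $D,\Gamma\ge1$. If $D\Gamma\le\gamma n/(40k^3)$, then $p\le1/2$. If $D\Gamma=o(n)$, then $p\to0$.*

*(b) Local algorithms. Suppose each $f_i\in\{\pm1\}$ is determined by a bounded-radius neighbourhood of variable $i$ in the factor graph, with independent random labels. Then $p\le e^{-\Omega(n)}$.*

*(c) Low sensitivity. Suppose $f$ takes values in $\{\pm1\}^n$, and resampling one random clause changes $o(n)$ output bits in expectation. Then $p\to0$.*

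*(d) Circuits. Let $n$ be a power of two and encode literals in binary. Suppose $f$ is computed by an unbounded fan-in AND/OR/NOT circuit of size $S$ and depth $r$, with $(C\log S)^{r-1}=o(n)$ for a suitable absolute constant $C$. Then $p\to0$.*

Parts (a) and (b) prove both parts of the Bresler–Huang conjecture. Together with their simulation of Fix, this shows that the threshold of random $k$-SAT for these two classes is $(1+o_k(1))2^k\ln k/k$.

The same method controls every cluster, including atypical ones. The classical results about all clusters [3, 14] require density $\Theta(2^k)$.

**Theorem 3.** *With probability at least $1-(2/e)^n$, every sequence $x_0,\dots,x_N$ of near-solutions of $\Phi$ with $d(x_i,x_{i+1})\le\gamma/k$ for all $i$ satisfies $d(x_0,x_N)\le3/(\varepsilon\ln k)$.*

Hypergraph 2-colouring is NAE-$k$-SAT without negations, yet it behaves differently.

**Theorem 4.** *For all sufficiently large $k$, a randomized polynomial-time algorithm w.h.p. finds a proper 2-colouring of the random $k$-uniform hypergraph whenever*
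$$m\le\frac65\cdot\frac{2^{k-1}\ln k}{k}\,n .$$

Section 6 shows that the analogue of Corollary 2(c) is false for hypergraphs. So stable algorithms already separate the two problems.

Our lower bounds concern stable algorithms. A lower bound for all polynomial-time algorithms in the satisfiable regime would imply $\mathrm P\ne\mathrm{NP}$, and we do not claim one. The constants $6/5$ and $k_0$ are not optimized.

### Ideas

The lower bound uses the overlap gap method [10, 16] for correlated instances [7]. As in [19, 5], we select solutions that each add a fixed amount of novelty.

Flipping $\delta n/k$ previously untouched variables has entropy about $\delta n\ln k/k$. It also creates new clauses that must be avoided, at a cost in log-probability about $1+\varepsilon$ times as large. This comparison is accurate only for short sequences, while a long sequence is needed to pay for the $2^n$ choices of the first solution. The new step is to use many short blocks, kept apart by a last-exit rule.

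The algorithm exploits a freedom that random negations remove. Changing the size of a colour class by $\Theta(n/k)$ changes the number of edges blocking a vertex from joining it by a constant factor. We approach balance from one side and use the slack to choose vertices that destroy unusually many monochromatic edges. Making safe flips and finishing with a matching are ideas from Fix [8].

In the proofs, $n$ is large in terms of $k$. Unless stated otherwise, $O(\cdot)$, $\Omega(\cdot)$ and $o(1)$ refer to $k\to\infty$, with constants depending at most on $\varepsilon$. Constants in $O_k$ and $\Omega_k$ may depend on $k$.

## 2. A forbidden configuration

Set
$$\delta=\frac\varepsilon{10},\quad \beta=\delta+2\delta^2,\quad W=\lceil\ln^2k\rceil,\quad J=\Big\lceil\frac{2k}{\varepsilon\delta W\ln k}\Big\rceil,\quad L=J(W+1).$$
Then $\gamma=\delta^3/2$ and $L<k$. We use the bound $\sum_{i\le a}\binom Ni\le(eN/a)^a$ for $0<a\le N$.

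### Definitions

A *schedule* is a sequence $I_0,\dots,I_T$ of $m$-element subsets of $\mathbb N$. Fix one. Let $(C_a)_{a\in\mathbb N}$ be independent random clauses, and let $\Phi^t$ consist of the clauses $C_a$ with $a\in I_t$.

A *state* is a pair $p=(t,x)$ with $0\le t\le T$ and $x\in\{\pm1\}^n$. It is *valid* if $x$ is a near-solution of $\Phi^t$. The distance between two states is the distance between their assignments. Define
$$V(t,x)=\{(a,C):\ a\in I_t,\ \text{all literals of the clause }C\text{ are false under }x\}.$$
Let $\mu$ give each pair $(a,C)$ mass $1/(mn^k)$. Then $\mu(V(p))=1$, and
$$\mu\big(V(t,x)\cap V(s,y)\big)=\frac{|I_t\cap I_s|}{m}\,(1-d(x,y))^k. \tag{1}$$
The *novelty* of $p$ relative to a collection $Y$ of states is
$$\nu(p\mid Y)=\mu\Big(V(p)\setminus\bigcup_{p'\in Y}V(p')\Big).$$

Let $d^*=\min(d,1-d)$, the distance up to a global sign change. States $(t,x)$ and $(s,y)$ are *linked* if
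$$|I_t\cap I_s|>k^{-4}m\qquad\text{and}\qquad d^*(x,y)\le 4\ln k/k .$$

A *block* is a sequence of states $p_0,\dots,p_W$ such that
$$\delta\le\nu(p_i\mid p_0,\dots,p_{i-1})\le\delta+\delta^2\qquad(1\le i\le W).$$
A *partial block* is a sequence of at most $W+1$ states satisfying the same inequalities.

A *chain* is a sequence of $J$ blocks with two properties:

1. States in different blocks are not linked.
2. The first state of each block after the first is within $d^*$-distance $5\ln k/k$ of a state in an earlier block.

Among these notions, only validity depends on the random clauses.

**Lemma 5.** *If $|Y|\le W$ and $\nu(p\mid Y)\le1/2$, then $p$ is linked to a state of $Y$ at distance at most $\ln(2W)/k$.*

*Proof.* Some $p'\in Y$ has $\mu(V(p)\cap V(p'))\ge1/(2W)$. Both factors in (1) are then at least $1/(2W)>k^{-4}$. ∎

**Lemma 6.** *A partial block has diameter at most $W\beta/k$. Given its states so far, there are at most $\exp((\beta+o(1))n\ln k/k)$ choices for the next assignment.*

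*Proof.* Let the assignments so far be $x_0,\dots,x_{i-1}$, and let $S$ be the set of coordinates where they do not all agree. Let $F$ be the set of coordinates outside $S$ where the next assignment $x_i$ differs from their common value.

Consider a clause that is all false under $x_i$ and contains a variable of $F$. It has a true literal under each earlier assignment. Hence
$$\delta+\delta^2\ge1-(1-|F|/n)^k\ge1-e^{-k|F|/n}.$$
Since $1-e^{-\beta}\ge\beta-\beta^2/2>\delta+\delta^2$, we get $|F|\le\beta n/k$. Each step replaces $S$ by $S\cup F$, so $|S|\le W\beta n/k$ throughout. This proves the diameter bound.

Put $\ell=\ln(2W)$. By Lemma 5, $x_i$ is obtained from an earlier assignment by flipping $F$ and at most $\ell n/k$ coordinates of $S$. The number of possibilities is at most
$$W\,(ek/\beta)^{\beta n/k}\,(eW/\ell)^{\ell n/k}.$$
Finally, $\ell\ln(eW/\ell)=O((\ln\ln k)^2)=o(\ln k)$. ∎

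**Proposition 7.** *The probability that some chain consists entirely of valid states is at most $(T+1)^k(2/e)^n$.*

*Proof.* Let $\Lambda=JW\delta\,n\ln k/k$, so that $\Lambda\ge2n/\varepsilon$.

*Counting chains.* There are at most $(T+1)^k$ choices for the times and $2^n$ for the first assignment. The first assignment of each later block has at most $\exp(6n\ln^2k/k)\le\exp(6Wn/k)$ choices. By Lemma 6, the number of chains is at most
$$(T+1)^k\,2^n\,e^{(1+3\delta)\Lambda}. \tag{2}$$

*The probability of one chain.* Fix a chain, and take the unions $U=\bigcup V(t,x)$ and $\bar U=\bigcup V(t,-x)$ over its states. The union over one block has measure at least $1+W\delta$. By (1), sets from different blocks intersect in measure at most $k^{-4}$. Therefore
$$\mu(\bar U)=\mu(U)\ge J(1+W\delta)-L^2k^{-4}\ge JW\delta+\tfrac12 .$$
Also, $\mu(V(t,x)\cap V(s,-y))\le k^{-4}$ for any two states of the chain. For different blocks this holds because the states are not linked. Within a block it holds because $d(x,y)\le1/2$. Thus $\mu(U\cup\bar U)\ge2JW\delta$.

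Let $X$ count the indices $a$ for which $(a,C_a)$ lies in $U$ (for SAT) or in $U\cup\bar U$ (for NAE). Then $X$ is a sum of independent indicators. In both cases its mean is at least
$$E:=qmJW\delta\ge(1+\varepsilon)\Lambda .$$
If all the states are valid, then $X\le L\gamma qm\le\delta^2E$. By the Chernoff bound, this has probability at most
$$\exp\big(-E[1-\delta^2-\delta^2\ln(\delta^{-2})]\big)\le e^{-(1-\delta)(1+\varepsilon)\Lambda},$$
where we used $\delta\le0.1$.

Multiply this by (2). Since $(1-\delta)(1+\varepsilon)-(1+3\delta)\ge\varepsilon/2$ and $\varepsilon\Lambda/2\ge n$, the claim follows. ∎

### Long paths contain chains

A *path* is a sequence of states in which consecutive states $(t,x)$ and $(s,y)$ satisfy $d(x,y)\le\gamma/k$ and $|I_t\cap I_s|\ge(1-\gamma)m$.

**Lemma 8.** *Suppose that no subsequence of the path $p_0,\dots,p_N$ is a chain. Then:*

*(a) $p_0$ and $p_N$ can be joined by fewer than $2k$ moves, each a link or a single step of the path;*

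*(b) $d^*(p_0,p_N)\le3/(\varepsilon\ln k)$.*

*Proof.* By (1), one step of the path changes the novelty relative to any fixed collection by at most $2\gamma\le\delta^2$.

Select states as follows, starting the first block at $p_0$.

- If the current block is incomplete, add the first later state whose novelty relative to this block is at least $\delta$. The last selected state has novelty zero, so the new state has novelty at most $\delta+\delta^2$.
- If the current block is complete, find the **last** index $i$ such that $p_i$ is linked to any selected state. Start the next block at $p_{i+1}$.

Every state is linked to itself, so the selected indices increase. The second rule ensures that states in different blocks are not linked. It also places each new starting state within $d^*$-distance $(4\ln k+\gamma)/k$ of an earlier block. Completing $J$ blocks would therefore give a chain.

So one of the rules fails, with at most $J$ blocks started. If the first rule fails, $p_N$ has novelty below $\delta$, and Lemma 5 links it to a selected state. If the second fails, then $i=N$, and again $p_N$ is linked to a selected state.

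Now work backwards from $p_N$. A selected state that is not first in its block is linked to an earlier state of that block, by Lemma 5. The first state of a later block reaches an earlier block by one path step and one link. We arrive at $p_0$ after at most $L$ links and $J$ steps. This proves (a).

The same route visits each block at most once. By Lemma 6 and $\beta\le1.2\delta$,
$$d^*(p_0,p_N)\le\frac{J(W\beta+5\ln k)}k\le\frac{2.4+o(1)}{\varepsilon\ln k}.$$
This proves (b). ∎

## 3. Proofs of the lower bounds

**Proof of Theorem 3.** Use the schedule with $T=0$. Outside an event of probability $(2/e)^n$, there is no valid chain. Lemma 8(b), applied to every prefix of the sequence, gives $d^*(x_0,x_i)\le3/(\varepsilon\ln k)$ for all $i$. The distance $d(x_0,x_i)$ starts at zero and changes by at most $\gamma/k$ per step. It therefore stays at most $3/(\varepsilon\ln k)$. ∎

**Proof of Theorem 1.** Fix the internal randomness of $A$. Call a pair of formulas *good* if $A$ succeeds on both and its outputs are within distance $\gamma/k$. Let $\pi$ be the probability that $(\Phi,\Phi_\rho)$ is good. We first show that $\pi\le e^{-\rho n/k^2}$.

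Put $T_0=\lceil5\ln k/\rho\rceil$ and $T=2kT_0$. Then $T\le12k\ln k/\rho\le12kn\ln k$. Starting from a random formula, apply the resampling operation $T$ times to obtain $\Phi^0,\dots,\Phi^T$. Let $\mathcal G$ be the event that all consecutive pairs are good.

*Lower bound on $\Pr[\mathcal G]$.* We use reversibility, as Huang and Sellke do [13]. The resampling kernel $K$ is symmetric. So is the matrix $M$ obtained from $K$ by setting the entries of pairs that are not good to zero. Take inner products with respect to the uniform distribution on formulas. Since $T$ is even, Jensen's inequality for the spectral measure of $M$ gives
$$\Pr[\mathcal G]=\langle1,M^T1\rangle\ge\langle1,M1\rangle^T=\pi^T .$$

*Upper bound on $\Pr[\mathcal G]$.* Give each newly sampled clause a new index. This defines a random schedule that is independent of the clauses. A clause survives $T_0$ steps with probability at most $k^{-5}$. Also $\rho\le\gamma/2$ and $m\ge2^{k-1}n/k$. By Hoeffding's inequality, with probability at least $1-2(T+1)^2e^{-n}$,
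$$|I_t\cap I_{t+1}|\ge(1-\gamma)m\ \text{ for all }t,\qquad |I_t\cap I_s|\le k^{-4}m\ \text{ whenever }|t-s|\ge T_0 .$$

Fix such a schedule. On $\mathcal G$, the states $(t,A(\Phi^t))$ form a path of valid states. A link or a step changes the time by at most $T_0$, so fewer than $2k$ moves cannot join time $0$ to time $T$. By Lemma 8(a), the path contains a chain. Proposition 7 now gives
$$\pi^T\le2(T+1)^2e^{-n}+(T+1)^k(2/e)^n\le e^{-n/4}.$$
Hence $\pi\le\exp(-\rho n/(48k\ln k))\le e^{-\rho n/k^2}$.

The kernel $K$ is a tensor product of positive semidefinite kernels. So the probability of success on both $\Phi$ and $\Phi_\rho$ is at least the square of the success probability. Averaging over the internal randomness and applying Jensen's inequality completes the proof. ∎

**Proof of Corollary 2.** In this proof all asymptotics are in $n$.

Let $A$ return a near-solution witnessing the success of $f$, if there is one. Suppose both runs succeed and the witnesses are more than $\gamma/k$ apart. Then $f(\Phi)$ and $f(\Phi_\rho)$ differ by at least 2 in at least $\gamma n/(3k)$ coordinates. Thus
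$$p^2\le e^{-\rho n/k^2}+\Pr\big[\|f(\Phi)-f(\Phi_\rho)\|^2\ge\gamma n/k\big]. \tag{3}$$

(a) The Efron–Stein decomposition $f=\sum_{|S|\le D}f_S$ over sets of clauses gives
$$\mathbb E\|f(\Phi)-f(\Phi_\rho)\|^2=2\sum_S\big(1-(1-\rho)^{|S|}\big)\mathbb E\|f_S\|^2\le2\rho D\Gamma n .$$
So $p^2\le e^{-\rho n/k^2}+2k\rho D\Gamma/\gamma$. Take $\rho=2k^2/n$ for the first claim and $\rho=(nD\Gamma)^{-1/2}$ for the second.

(b) For every $\theta>0$ there is $\theta'>0$ such that, with probability at least $1-e^{-n}$, every set of at most $\theta'n$ variables meets at most $\theta n$ clauses. Indeed, the failure probability is at most $2^{n+m}(k\theta')^{\theta n}$.

Apply this statement a bounded number of times in both formulas, and take $\rho$ to be a small enough constant. With probability $1-e^{-\Omega(n)}$, fewer than $\gamma n/(4k)$ variables have a resampled clause in their neighbourhood in either formula. All other outputs agree, so (3) gives the claim.

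(c) Let $s$ be the expected number of changed bits in the hypothesis. Resampling the clauses one at a time shows that $\mathbb E\|f(\Phi)-f(\Phi_\rho)\|^2\le4\rho ms$. Take $\rho=(n\max(s,1))^{-1/2}$ in (3).

(d) By Boppana's theorem [4], each output bit has total influence at most $(C\log S)^{r-1}$. Resampling a clause amounts to resampling its bits one at a time. Hence $s\le n(C\log S)^{r-1}/m=o(n)$, and (c) applies. This route from stability to circuits follows [9]. ∎

## 4. Hypergraph 2-colouring: the sweep

The algorithm has two parts. A greedy sweep leaves very few monochromatic edges, and a repair step removes them. The notation below is independent of Sections 2 and 3. We ignore the rounding of set sizes.

### Setup

Put
$$\kappa=1.202,\qquad\zeta=0.725,\qquad t_0=10^{-3},\qquad t_1=1-\frac1{\ln k},\qquad\alpha=\kappa\,\frac{2^{k-1}\ln k}{k}.$$
These constants satisfy
$$\kappa^2<2\zeta(1-t_0)^2. \tag{4}$$

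The algorithm first draws a Poisson number with mean $\alpha n$, which w.h.p. exceeds $m$. It adds random edges until there are that many. We may therefore assume that the $k$-sets have independent Poisson multiplicities with equal means summing to $\alpha n$.

The *weight* of a family of $k$-sets is the expected number of edges in it. We use deferred decisions in the following form. If disjoint families are inspected adaptively, the uninspected multiplicities remain independent Poisson variables. If designated inspections always have total weight at most $w$, the number of edges they find is stochastically dominated by $\mathrm{Po}(w)$. We also use the bound $\Pr[\mathrm{Po}(w)\ge j]\le(ew/j)^j$.

For $0<t<1$ define
$$u(t)=\frac{2(1-t)^2}{t^2},\qquad c(t)=\frac{2(1-t)}{t^2},\qquad g=c\ln\frac cu-c+u .$$

**Lemma 9.** *For $0<t<1$ we have $g(t)+\zeta t^2\le1-0.002\,t^2$.*

*Proof.* Expanding the logarithm gives
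$$g(t)=\frac{2(1-t)}{t^2}\Big(\ln\frac1{1-t}-t\Big)=1-\sum_{i\ge1}\frac{2t^i}{(i+1)(i+2)} .$$
Hence
$$\frac{1-g(t)}{t^2}\ge\psi(t):=\frac1{3t}+\frac16+\frac t{10}+\frac{t^2}{15}+\frac{t^3}{21}+\frac{t^4}{28}.$$
On $(0,1/2]$ we have $\psi>5/6$. The function $\psi$ is convex, with $\psi(0.9)>0.739$ and $0<\psi'(0.9)<0.03$. Its tangent at $0.9$ shows that $\psi>0.727$ on $[1/2,1]$. ∎

All vertices start red, and the sweep turns some of them blue. When there are $b$ blue vertices, define $\theta$ and the *clock* $t>0$ by
$$b=\frac n2\Big(1+\frac\theta k\Big),\qquad\kappa e^\theta=\zeta t^2 .$$
An edge is *red* if all its vertices are red. Let $R$ be the current number of red edges. We aim to keep $R$ below the budget
$$h(t)=\frac{n\ln k}{2k}\,u(t).$$
Since $dt/d\theta=t/2$ and $d\theta/db=2k/n$,
$$\frac{dh}{db}=-c(t)\ln k. \tag{5}$$

### The rule

Split $[n]$ into consecutive intervals $P_0,P_1,P_2,P_3$, with $|P_1|=n/\ln k$ and $|P_2|=|P_3|=n/20$. Cut $P_0$ and $P_1$ into batches of $n/k^3$ vertices.

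A red vertex $v$ is *blocked* if some edge consists of $v$ and $k-1$ blue vertices, with at least two of these blue vertices in $P_0$.

Process the vertices in order. **Turn $v$ blue if it is not blocked and lies in at least $j$ red edges.** The threshold $j$ is set as follows. In $P_0$ and $P_1$ it is fixed for each batch, using the values of $t$ and $R$ at the start of the batch.

| Interval | Threshold $j$ |
|---|---|
| $P_0$ | $0$ if $t<t_0$; otherwise $\infty$ |
| $P_1$, with $t<t_1$ | $\lceil c(t)\ln k\rceil$ if $R\ge h(t)$; otherwise $0$ |
| $P_1$, with $t\ge t_1$ | $\infty$ |
| $P_2$ | $1$ |
| $P_3$ | $\infty$ |

Abort after $P_0$ if $t<t_0$. Abort after $P_1$ if $R>2n/(k\ln k)$.

A batch advances the clock by $O(k^{-2})$. Each vertex turned blue in $P_2$ destroys a red edge, so $P_2$ advances $\theta$ by at most $4/\ln k$. Thus $t\le1+o(1)$ always. From the end of $P_0$ onwards, both colour classes have size $(1/2+O(1/k))n$.

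Let $B_0$ be the blue set after $P_0$. Call a $k$-set *inner* if it avoids $B_0$, and *reddish* if it has at most one vertex in $B_0$.

The blocking test for $v$ inspects only $k$-sets whose largest vertex is $v$ and which have at least two vertices in $B_0$. So different tests inspect disjoint families, and no test inspects a reddish set. Up to a factor tending to 1 as $n\to\infty$, the weight of a test is at most
$$k\alpha(b/n)^{k-1}=\kappa(1+\theta/k)^{k-1}\ln k. \tag{6}$$
This increases with $b$. For $t\ge t_0$ it equals $(1+O(1/k))\zeta t^2\ln k$. In particular, every test has weight at most $\frac34\ln k$. Given the past, each vertex is therefore unblocked with probability at least $k^{-3/4}$.

**Lemma 10.** *W.h.p. the sweep does not abort.*

*Proof.* *The interval $P_0$.* While $\theta\le-\ln k$, the weight (6) is $O(\ln k/k)$. So w.h.p. $\theta$ reaches $-\ln k$ within $0.6n$ vertices. At most $n\ln k/k$ more blue vertices are then needed. Each vertex is accepted with probability at least $k^{-3/4}$, so w.h.p. this takes at most $2nk^{-1/4}\ln k$ further vertices. Thus $P_0$ ends with $t=t_0+O(k^{-2})$.

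*The inner edges.* These are the red edges at this point, and none has been inspected. W.h.p. they have the following three properties.

(i) Their number is at most $h(t)$. Indeed, their weight is
$$(1+O(1/k))\,\kappa e^{-\theta}\,\frac{n\ln k}{2k}=(1+O(1/k))\,\frac{\kappa^2}{\zeta t^2}\cdot\frac{n\ln k}{2k},$$
and (4) applies.

(ii) Each batch of $P_1$ meets at most $n/k^2$ of them. The relevant weight is $O(n\ln k/k^3)$.

(iii) At most $n/k^2$ of them have more than $20k/\ln k$ vertices in $P_1$. A uniform inner set has $(2+o(1))k/\ln k$ vertices there on average. It exceeds the bound with probability at most $e^{-k/\ln k}$.

*The budget is maintained.* We claim that $R\le h(t)+n/k^2$ after each batch of $P_1$. Initially this holds by (i). The function $c$ is decreasing, so by (5) a batch with threshold $\lceil c(t)\ln k\rceil$ cannot increase $R-h$. A batch with threshold $0$ starts with $R-h<0$ and increases it by $O(n\ln k/k^3)$. This proves the claim.

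Since $h(t_1)=(1+o(1))n/(k\ln k)$, it remains to show that the clock reaches $t_1$. This requires $O(n/k)$ new blue vertices.

*The clock advances.* Label the inner edges and reveal their number. As each vertex of $P_1$ is processed, reveal which inner edges contain it. Given this information, the unrevealed parts of the inner edges are independent uniform subsets, of known sizes, of the remaining vertices of $[n]\setminus B_0$.

Suppose that the information revealed so far does not contradict (ii) or (iii). Consider a vertex $v$ in a batch that starts at clock $t<t_1$ and has threshold $j=\lceil c(t)\ln k\rceil$.

At least $h(t)-2n/k^2$ red edges have at most $20k/\ln k$ revealed vertices. Each of them contains $v$ independently, with probability at least $(1-O(1/\ln k))\,2k/n$. Also $h(t)\ge n/(k\ln k)$. So the number of red edges at $v$ dominates a binomial variable with $\Omega_k(n)$ trials and mean
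$$\lambda=(1-O(1/\ln k))\,u(t)\ln k .$$
By Poisson approximation and Stirling's formula, this number is at least $j$ with probability at least
$$\tfrac12e^{-\lambda}\frac{\lambda^j}{j!}\ \ge\ \exp\Big(-\big[j\ln\tfrac j\lambda-j+\lambda\big]-O(\ln\ln k)\Big)\ \ge\ k^{-g(t)}(\ln k)^{-O(1)} .$$
For the last step, note that $u(t)\ln k$ and $c(t)\ln k$ lie between $2/\ln k$ and $O(\ln k)$. Rounding $j$ changes the bracket by $O(\ln\ln k)$, and the error in $\lambda$ changes it by $O(1)$.

Independently, $v$ is unblocked with probability at least $\frac12k^{-\zeta t^2}$, by (6). By Lemma 9, $v$ turns blue with conditional probability at least $k^{-1+\xi}$, where $\xi=0.001\,t_0^2$. The same bound holds in batches with threshold $0$.

Finally, $|P_1|k^{-1+\xi}=(k^\xi/\ln k)\cdot n/k$, and $k^\xi/\ln k\to\infty$. Comparison with a binomial variable shows that w.h.p. the clock reaches $t_1$. ∎

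### What the sweep leaves

From now on, colours refer to the end of the sweep. A vertex is *free* if it lies in $P_3$ and is not blocked. A *seed* is a reddish edge with at least one of these defects:

- it is red;
- it contains no free vertex;
- it has fewer than $k/2$ red vertices in $P_0$.

Put $\sigma=k^{-30}$.

**Lemma 11.** *W.h.p. there are at most $\sigma n/2$ seeds.*

*Proof.* Perform the blocking test for every vertex of $P_2\cup P_3$ when it is processed. Given the past and all the reddish edges, the vertex is unblocked with probability at least $k^{-3/4}$.

By thinning, we can mark some unblocked vertices as *lucky* so that the marks are independent $\mathrm{Bernoulli}(k^{-3/4})$ variables, independent of $B_0$ and the reddish edges. If the sweep has aborted, just draw independent marks.

W.h.p. each of $P_2$ and $P_3$ has $\Omega(k^{-3/4}n)$ lucky vertices. Condition on $B_0$ and on the marks. The reddish edges are still Poisson, with total weight $O(n\ln k)$.

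A uniform reddish set misses the lucky vertices of $P_2$, or those of $P_3$, with probability $e^{-\Omega(k^{1/4})}$. The set $P_0\setminus B_0$ is a $0.8-o(1)$ fraction of $[n]\setminus B_0$. So a uniform reddish set has fewer than $k/2$ vertices in it with probability $e^{-\Omega(k)}$. W.h.p. at most $\sigma n/2$ reddish edges have one of these properties.

No other reddish edge is a seed. Its lucky vertex in $P_3$ is free. Its lucky vertex in $P_2$ would have turned blue if the edge had still been red. ∎

## 5. The repair step

An edge that is not reddish cannot be entirely blue, because its last vertex would have been blocked. So there are three kinds of edges:

- *reddish* edges;
- *bluish* edges, which are not reddish and have exactly one red vertex;
- *hidden* edges, which are not reddish and have at least two red vertices.

A hidden edge has at least two vertices of each colour. The sweep has not inspected any hidden $k$-set.

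**Lemma 12.** *W.h.p. the following hold.*

*(a) Every set $X$ with $|X|\ge\sigma n$ meets at most $k^2|X|$ reddish edges, and contains the red vertex of at most $k^2|X|$ bluish edges.*

*(b) For every set $X$ with $|X|\le n/k$, at most $|X|/2$ edges have at least $k/2$ vertices in $X$.*

*Proof.* Write $s=|X|$.

(a) Fix $X$. Given $B_0$, the reddish sets meeting $X$ have weight $O(sk\ln k)$.

To find the bluish edges, retest each red vertex of $X$ against the final blue set, inspecting only $k$-sets not inspected before. By (6), the original test and the retest of one vertex have total weight at most $\ln k$. A bluish set can only be inspected by a test of its red vertex. So the second count is dominated by $\mathrm{Po}(s\ln k)$.

Each count exceeds $k^2s$ with probability at most $e^{-k^2s}$. There are at most $(e/\sigma)^s$ sets of size $s$, so a union bound applies.

(b) The relevant weight is at most $n4^k(s/n)^{k/2}$. The probability that some set of size $s\ge1$ fails is at most
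$$\Big(\frac{en}s\Big)^s\Big(2e\,4^k(s/n)^{k/2-1}\Big)^{s/2}=\Big(2e^34^k(s/n)^{k/2-3}\Big)^{s/2}\le(s/n)^{s/2}.$$
The sum over $1\le s\le n/k$ tends to zero as $n\to\infty$. ∎

### Choosing the vertices to recolour

For each reddish edge that is not a seed, call its first free vertex its *helper*. Given a family $\mathcal S$ of edges, define four sets of vertices.

1. $Z_1$ is the union of the edges of $\mathcal S$.
2. $Z_2$ is $Z_1$ together with $e\cap P_0$ for every non-seed reddish edge $e$ whose helper is in $Z_1$.
3. $Z$ is $Z_2$ together with all vertices of the bluish edges whose red vertex is in $Z_2$.
4. $G$ is the set of helpers of the non-seed reddish edges that meet $Z$.

All four sets grow with $\mathcal S$. Step 3 adds only blue vertices, and $P_3$ is entirely red. Hence
$$\text{every red vertex of }Z\text{ is in }Z_2,\qquad\text{and}\qquad Z\cap P_3=Z_1\cap P_3. \tag{7}$$

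Start with $\mathcal S$ equal to the family of seeds. While some hidden edge outside $\mathcal S$ has all its red vertices, or all its blue vertices, in $Z\cup G$, add it to $\mathcal S$ and recompute the sets.

**Lemma 13.** *W.h.p. this process ends with $|Z\cup G|\le k^{-20}n$.*

*Proof.* Condition on the sweep and on all reddish and bluish edges. Assume the conclusions of Lemmas 11 and 12(a). The hidden edges are still Poisson.

Suppose $|\mathcal S|\le\sigma n$. Applying Lemma 12(a), after enlarging sets if necessary, gives
$$|Z_1|\le k\sigma n,\qquad|Z_2|\le2k^4\sigma n,\qquad|Z|\le3k^7\sigma n,\qquad|G|\le3k^9\sigma n .$$
So $|Z\cup G|\le\tau n$, where $\tau=k^{-20}$.

Inspect a hidden $k$-set only when it meets the condition for being added, and halt if $|\mathcal S|$ reaches $\sigma n$. Every inspected set has two vertices in the last set $Z\cup G$. Its other vertices lie in the union of $Z\cup G$ and one colour class. The total inspected weight is therefore
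$$O\Big(\alpha n\,k^2\tau^2\big(\tfrac12+O(1/k)\big)^{k-2}\Big)=O(\tau^2nk\ln k)\le k^{-38}n .$$
W.h.p. fewer than $\sigma n/4$ hidden edges are found. So the process ends before $|\mathcal S|$ reaches $\sigma n$. ∎

### Proof of Theorem 4

Call an edge *heavy* if it has at least $k/2$ vertices in the final set $Z$. Every edge of $\mathcal S$ is heavy.

By Lemmas 12(b) and 13, any $r$ heavy edges together cover at least $2r$ vertices of $Z$. By Hall's theorem, we can assign to each heavy edge two of its vertices in $Z$, with no vertex assigned twice. A bipartite matching algorithm finds such an assignment.

Colour one vertex of each assigned pair red and the other blue. Colour $G\setminus Z$ blue. Leave all other vertices unchanged.

Every heavy edge now has both colours. Let $e$ be an edge that is not heavy.

- **$e$ is hidden.** It is not in $\mathcal S$, so it has a red vertex and a blue vertex outside $Z\cup G$. Both keep their colours.
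- **$e$ is bluish.** Its red vertex is not in $Z_2$, since otherwise $e\subseteq Z$. By (7), that vertex is not in $Z$. It is blocked, so it is not in $G$ either, and it stays red. One of the $k-1$ blue vertices of $e$ lies outside $Z$ and stays blue.
- **$e$ is reddish.** It is not a seed, so it has at least $k/2$ red vertices in $P_0$. One of them lies outside $Z$, and it stays red because $G\subseteq P_3$. If $e$ misses $Z$, it keeps a blue vertex from the sweep. If $e$ meets $Z$, its helper is in $G$. The helper is not in $Z_1$, since otherwise step 2 would have made $e$ heavy. By (7), the helper lies in $G\setminus Z$ and becomes blue.

The colouring is therefore proper, and every step takes polynomial time. ∎

## 6. Stable algorithms separate the two problems

**Proposition 14.** *In the setting of Theorem 4, there is a randomized algorithm with the following properties. Resampling one edge changes $O_k(1)$ output colours in expectation. With probability $\Omega_k(1)$, its output is within distance $k^{-20}$ of a proper colouring.*

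*Proof.* Add random edges as before, capping the total at $2\alpha n$. There are $O_k(1)$ possible sequences of batch thresholds. Guess one uniformly at random and run the sweep with it, without aborting. With probability $\Omega_k(1)$, the guess is the sequence used in Section 4. Section 5 then gives the claim about distance.

For the sensitivity we count increasing paths, as in [15]. Replace an edge $e$ by $e'$. If the decision at a vertex $v$ changes, then either $v\in e\cup e'$, or $v$ shares another edge with an earlier vertex whose decision changed.

So $v$ ends an increasing sequence $v_0<\dots<v_\ell$ with $v_0\in e\cup e'$, in which consecutive vertices share one of the other edges. In a shortest such sequence these edges are distinct. A random edge contains two given vertices with probability at most $k^2/n^2$. The expected number of such sequences is therefore at most
$$2k\sum_{\ell\ge0}\frac{n^\ell}{\ell!}\Big(2\alpha n\cdot\frac{k^2}{n^2}\Big)^\ell=2k\,e^{2\alpha k^2}=O_k(1).\qquad∎$$

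By Corollary 2(c), no algorithm with these two properties exists for NAE-$k$-SAT at density $1.2\,\alpha_{\rm sh}$. The exact threshold for stable algorithms in hypergraph 2-colouring remains open.
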